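\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}\nolimits}
\def\nind{\mathop{\not\!\!\mathpalette\Ind{}}\nolimits}
\newcommand{\M}{\mathcal{M}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\cl}{cl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{$\mathcal{M}$-Rank at Limit Ordinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

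We settle Newelski's $\M$-gap conjecture. It says that the $\M$-rank of a type in a small stable theory, or of an orbit in a small profinite structure, is either finite or $\infty$. The conjecture is false:

\begin{theorem}\label{AllOrdinals}
For every countable ordinal $\alpha$ there is a small profinite structure with an orbit of $\M$-rank $\alpha$, and a small weakly minimal theory with an isolated type of $\M$-rank $\alpha$.
\end{theorem}

\noindent But it becomes true once the value $\infty$ is excluded:

\begin{theorem}\label{Finite}
If no orbit of a small profinite structure has $\M$-rank $\infty$, then every orbit has finite $\M$-rank. The same holds for the types over finite sets in a small stable theory.
\end{theorem}

$\M$-rank is the companion of Lascar rank that measures multiplicity. Lascar rank counts forking extensions of a type, and $\M$-rank counts the nonforking extensions which cut its set of strong types down to a nowhere dense subset. Newelski introduced it in [N1], in his work on Vaught's conjecture for superstable theories. He studied the gap conjecture in [N2] and carried it over to profinite structures in [N4]. Structures in which the value $\infty$ does not occur are called \textit{m-stable}. The conjecture was known for m-normal structures [N2, N4], m-normality being the analogue of one-basedness, and Wagner [W] proved that m-stable groups have finite rank.

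Our starting point is Lange's study [L] of Lascar rank in expansions. There the finite ranks are elementary and the whole difficulty lies at limit ordinals. For $\M$-rank, monotonicity under expansions turns out to be easy at every ordinal (Proposition \ref{Expansion}). The serious question is whether limit stages are ever reached, and the two theorems answer it. Expansions reappear in the answer: the orbit in Theorem \ref{AllOrdinals} has rank $1$ in its induced structure when $\alpha>0$, and acquires rank $\alpha$ only through further sorts.

Theorem \ref{Finite} resembles the theorem of Cherlin, Harrington and Lachlan [CHL] that $\aleph_0$-categorical $\aleph_0$-stable theories have finite rank. Their proof rests on local modularity of strongly minimal sets. The corresponding statement is not known here, and we do not prove it. We show instead that an orbit of rank $\omega$ carries a geometry with infinite lines. Moving a line inside a plane shows that its points have coordinates in a skew line, and the resulting binding group has open orbits on pairs. This contradicts Wagner's theorem that small m-stable profinite groups are abelian-by-finite. The tools are local versions of standard ones: the analysis of types of finite rank and the binding group (see [P]), and the use of multiple transitivity to bound nonorthogonality, as in [FJM].

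For Theorem \ref{AllOrdinals} we build a tower of finite structures in which every curve receives its own independent coordinates at the next level. The device is similar to the one behind the finite covers of Hodkinson and Otto [HO]. The resulting structures are not m-normal, which answers another question of Newelski. A second tower shows that m-stability cannot be dropped from Wagner's theorem either. This refutes Newelski's conjecture on small profinite groups [N3] and its counterpart for rings [KW]:

\begin{theorem}\label{Groups}
There is a small profinite group with no open abelian subgroup, and a small profinite ring with no open null subring.
\end{theorem}

We treat the m-stable case first. The two constructions, in Sections \ref{Towers} and \ref{Heis}, can be read directly after Section \ref{Prelim}.

\section{Orbits and Independence}\label{Prelim}

A \textit{profinite structure} is a pair $(X,G)$, where $X$ is a profinite space and $G$ is a profinite group acting continuously on $X$, both metrizable. Thus $X$ is the limit of a sequence of finite $G$-sets. The structure is \textit{small} if $G$ has countably many orbits on each $X^n$. If $X$ is a profinite group or ring and $G$ acts by automorphisms, we speak of a \textit{small profinite group} or \textit{ring}. For the rest of this section $(X,G)$ is small.

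An \textit{imaginary} is a point $e$ of a Hausdorff space on which $G$ acts continuously, such that the stabilizer $G_e$ contains an open subgroup of the stabilizer of some finite tuple from $X$. We will use closed sets and continuous maps as imaginaries. Letters $a,b,A,B,\dots$ denote finite tuples of imaginaries, and $o(a/A)$ is the orbit $G_Aa$. We write $a\in\acl(A)$ if this orbit is finite, $a\in\dcl(A)$ if it is a point, and $a\equiv_A b$ if it contains $b$. To \textit{name} $A$ is to replace $G$ by $G_A$.

By smallness, $G_A$ has countably many orbits on any finite product of orbits. So by Baire category the open $G_{AB}$-orbits in $o(a/A)$ have dense union, and the other orbits are nowhere dense.

\begin{definition}
We write $a\ind_A B$ if $o(a/AB)$ is open in $o(a/A)$. The rank $\M$ is the foundation rank of this relation: $\M(a/A)\geq\alpha+1$ iff $a\nind_AB$ and $\M(a/AB)\geq\alpha$ for some $B$, with the usual clause at limits. The structure is \textit{m-stable} if all ranks are ordinals.
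\end{definition}

\begin{fact}[see {[N4], [W]}]\label{Basic}
\begin{enumerate}
\item Independence is symmetric and transitive, and is unaffected by algebraic elements. We have $a\ind_Aa$ iff $a\in\acl(A)$.
\item Given $a,A,B$, there is $a'\equiv_Aa$ with $a'\ind_AB$.
\item If $\M(a/A)<\infty$, then $a\ind_AB$ iff $\M(a/AB)=\M(a/A)$, and every ordinal below $\M(a/A)$ has the form $\M(a/AB)$.
\item $\M(a/Ab)+\M(b/A)\leq\M(ab/A)\leq\M(a/Ab)\oplus\M(b/A)$.
\item Ranks are the same whether or not imaginary parameters are allowed, and are unchanged on passing to an open subgroup of $G$.
\end{enumerate}
\end{fact}

Note also that $a\ind b$ iff $o(ab)$ is open in $o(a)\times o(b)$.

\begin{remark}\label{Theories}
Let $T$ be a small stable theory. The \textit{trace} of $p\in S(A)$ is the set of its extensions to $\acl^{eq}(A)$. By definition, $\M(p)\geq\alpha+1$ if $p$ has a nonforking extension to a finite set which has rank at least $\alpha$ and is consistent with only a nowhere dense part of the trace.

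Let $G$ be the group of elementary permutations of $\acl^{eq}(A)$ fixing $A$, and let $X$ be the one-point compactification of the disjoint union of the spaces $S_n(\acl^{eq}(A))$. Pairs of strong types correspond to strong types of independent pairs, so $(X,G)$ is small. The automorphisms fixing $AB$ induce exactly the stabilizer in $G$ of the strong type of $B$ over $A$, and strong types have unique nonforking extensions. Hence $\M(p)$ is the rank of the trace of $p$ as an orbit in $(X,G)$.

Conversely, given a small $(X,G)$, equip $X\times\omega$ with the preimages of all $G$-invariant clopen subsets of the $X^n$. These include a refining sequence of finite equivalence relations. Once their classes are named, we have only unary predicates. So the theory is weakly minimal, and the strong type of a tuple is given by its equalities and its image in $X^n$. Automorphisms of a saturated model act on the classes exactly as $G$ does. Hence the theory is small, and the $\M$-ranks of its $1$-types are those of the orbits in $X$. A clopen orbit gives an isolated type.

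It therefore suffices to prove Theorems \ref{AllOrdinals} and \ref{Finite} for profinite structures.
\end{remark}

Here is the analogue for $\M$-rank of the problem considered in [L].

\begin{prop}\label{Expansion}
Let $G^+$ be a closed subgroup of $G$ such that $(X,G^+)$ is small, with rank $\M^+$. If $a,A$ are tuples from $X$ and $G^+(a,A)$ is open in $G(a,A)$, then $\M^+(a/A)\geq\M(a/A)$. In particular, every $G$-orbit contains a $G^+$-orbit of at least the same rank.
\end{prop}
\begin{proof}
We show by induction that $\M(a/A)\geq\alpha$ implies $\M^+(a/A)\geq\alpha$. Limit stages are trivial. Suppose $a\nind_AB$ and $\M(a/AB)\geq\alpha$. The part of $G(a,A,B)$ lying over $G^+(a,A)$ is open and $G^+$-invariant, so it contains an open $G^+$-orbit. After conjugating $B$ over $aA$, we may assume that this orbit is $G^+(a,A,B)$. By induction $\M^+(a/AB)\geq\alpha$. Now $G^+_Aa$ is open in $o(a/A)$, while $G^+_{AB}a\subseteq o(a/AB)$ is nowhere dense there. So $\M^+(a/A)\geq\alpha+1$.
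\end{proof}

\section{Finding Orbits of Rank One}

In this section and the next two, $(X,G)$ is small and m-stable. We begin with a substitute for canonical bases.

\begin{lemma}\label{Meet}
If $a\ind_BC$ and $a\ind_CB$, then the set $e=o(a/BC)$, regarded as an imaginary, lies in $\acl(B)\cap\acl(C)$ and satisfies $a\ind_eBC$.
\end{lemma}
\begin{proof}
The set $e$ is clopen in $o(a/B)$, so its stabilizer in $G_B$ is open and $e\in\acl(B)$. Likewise $e\in\acl(C)$. Since $G_{BC}$ fixes $e$, we have $o(a/BC)\subseteq o(a/e)\subseteq o(a/BC)$.
\end{proof}

\begin{lemma}\label{Base}
Given $a$ and $B$, there is a $B$-independent tuple $\bar a$ of points of $o(a/B)$ such that $a\ind_B\bar a$ and $a\ind_{\bar a}B$. Hence there is $e\in\acl(B)\cap\acl(\bar a)$ with $a\ind_eB$. Moreover the set $o(a/B)$ is algebraic over finitely many of its points.
\end{lemma}
\begin{proof}
Choose a $B$-independent tuple $\bar a$ from $o(a/B)$ with $\M(B/\bar a)$ minimal. Conjugating over $B$, we may assume $\bar a\ind_Ba$. Minimality then gives $B\ind_{\bar a}a$, and Lemma \ref{Meet} gives $e=o(a/B\bar a)$. Finally $o(a/B)$ is a finite union of $G_B$-translates of $e$, each algebraic over a translate of $\bar a$.
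\end{proof}

In this lemma $\M(a/\bar a)=\M(a/B)$. Applying it over arbitrary bases and inducting on rank, we obtain:

\begin{cor}\label{Restrict}
If $p$ is an orbit, then tuples from $p$ have the same ranks in $(p,G)$ as in $(X,G)$.
\end{cor}

An orbit need not have a unique generic extension, so in dealing with nonorthogonality we keep track of individual points.

\begin{definition}
Suppose $\M(a/A)=\M(b/B)=1$. We say that $(a,A)$ and $(b,B)$ are \textit{linked by} $E$ if $E$ contains $AB$, and $a,b$ are interalgebraic but not algebraic over $E$.
\end{definition}

\begin{lemma}\label{Compose}
Suppose $E$ links $(a,A)$ to $(b,B)$, and $E'$ links $(b,B)$ to $(c,C)$. If $E'\ind_{Bb}E$, then $EE'$ links $(a,A)$ to $(c,C)$. This hypothesis can always be arranged by conjugating $E'c$ over $Bb$.
\end{lemma}
\begin{proof}
We have $E'\ind_Bb$, hence $E'\ind_BEb$, hence $b\notin\acl(EE')$.
\end{proof}

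The next lemma links a curve inside an orbit of finite rank to something that does not depend on the choice of curve through the given point.

\begin{lemma}\label{Analysis}
Suppose $\M(y/P)<\omega$, $\M(y/C)=1$ and $y\notin\acl(PC)$. Then there are tuples $P\subseteq W\subseteq B$ and $b\in\acl(By)$ such that $W\in\acl(Py)$, $B\ind_WCy$, and $BC$ links $(y,C)$ to $(b,B)$.
\end{lemma}
\begin{proof}
Choose $W\in\acl(Py)\cap\acl(PC)$ containing $P$, with $m=\M(y/W)$ minimal. Then $m\geq1$. Any $e\in\acl(Wy)\cap\acl(WC)$ is independent from $y$ over $W$ by minimality, so
\[\acl(Wy)\cap\acl(WC)=\acl(W).\tag{$*$}\]

Choose $b$ with $\M(y/Wb)=m-1$ and $\M(b/W)$ minimal. The latter rank is nonzero, and it is finite by Lemma \ref{Base}. Choose $B\supseteq W$ with $\M(b/B)=1$ and $B\ind_{Wb}y$, so that $\M(y/Bb)=m-1$.

Suppose $\M(y/B)=m-1$. Lemma \ref{Meet} then gives $e\in\acl(B)\cap\acl(Wb)$ with $\M(y/We)=m-1$. Since $\M(b/W)=\M(b/We)+\M(e/W)$, the choice of $b$ forces $b\in\acl(We)\subseteq\acl(B)$, which is false. So $\M(y/B)=m$. This means that $B\ind_Wy$ and $y\nind_Bb$, whence $b\in\acl(By)$.

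Conjugating over $Wy$, we may assume $Bb\ind_{Wy}C$. Then $B\ind_WCy$, and so $y\notin\acl(BC)$. If we had $b\in\acl(BC)$, then also $Bb\ind_{WC}y$. Lemma \ref{Meet} and $(*)$ would give $Bb\ind_Wy$, contradicting $y\nind_Bb$. So $b\in\acl(By)\setminus\acl(BC)$, and as $\M(y/BC)=1$ we get $y\in\acl(BCb)$.
\end{proof}

\section{Binding Groups}

We use the following theorem of Wagner.

\begin{fact}[{[W]}]\label{Wagner}
A small m-stable profinite group has an open abelian subgroup.
\end{fact}

It implies that nonorthogonality is always detected by two points.

\begin{prop}\label{TwoPoints}
Let $Y$ be a $G$-invariant set of imaginaries. Suppose that every independent pair of points of $o(y)$ is independent from every finite tuple from $Y$. Then there are no $E$ and $u\in Y$ with $y\ind E$ and $u\in\acl(Ey)\setminus\acl(E)$.
\end{prop}
\begin{proof}
Suppose that $E$ and $u$ exist. Let $Q$ consist of the imaginaries algebraic over finite tuples from $Y$.

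\textit{Step 1: coordinates.} Apply Lemma \ref{Base} to $Eu$ over $y$. We get conjugates $E_1u_1,\dots,E_nu_n$, independent over $y$, and an element $v\in\acl(y)\cap\acl(\bar E\bar u)$ with $Eu\ind_vy$. Since $Eu\nind y$, the element $v$ is not algebraic. Put $f=\bar E$. Then $f\ind y$, so $f\ind v$. An independent pair from $o(v)$ is algebraic over an independent pair from $o(y)$, so it is independent from every element of $Q$.

Apply Lemma \ref{Base} again to get $q\in Q\cap\acl(fv)$ with $\bar u\ind_qfv$. As $v\in\acl(f\bar u)$, the elements $v$ and $q$ are interalgebraic over $f$.

Choose $c\in Q$ with $\M(f/c)$ minimal and $c\ind_fv$, and name $c$. The properties just listed are preserved, and now $f$ is independent from every element of $Q$.

Put $f_1q_1=fq$, and take $f_2q_2\equiv_vf_1q_1$ with $f_2\ind_vf_1$. Then $f_1,f_2,v$ are independent. After passing to an open subgroup we have $G_{f_iv}=G_{f_iq_i}$ for $i=1,2$. Choose an open normal subgroup $N$ with $Nf_1\times Nf_2\times Nv\subseteq o(f_1f_2v)$, and replace $G$ by the stabilizer of these three sets $F_1,F_2,V$. Now $G$ is transitive on $F_1\times F_2\times V$, and $V$ is infinite.

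The orbit $o(vq_i/f_i)$ is the graph of a continuous injection $h_i\colon V\to o(q_i)$. The group $G$ acts on such maps by $g\cdot h=ghg^{-1}$, and $g\cdot h_i$ depends only on $gf_i$. Let $\mathcal H$ be the orbit of $h_2$, a compact set in the uniform topology.

\textit{Step 2: the group.} Let $\Sigma$ be the set of homeomorphisms $\sigma$ of $V$ with $\mathcal H\circ\sigma\subseteq\mathcal H$. The map $\sigma\mapsto h_2\circ\sigma$ identifies $\Sigma$ with a closed subset of $\mathcal H$. Thus $\Sigma$ is a compact submonoid of the homeomorphism group of $V$, hence a subgroup, and it is profinite. The group $G$ acts on it by conjugation. Each $\sigma$ is an imaginary, being fixed by the stabilizer of $(h_2,h_2\circ\sigma)$, and there are no more $G$-orbits on $\Sigma^n$ than $G_{h_2}$-orbits on $\mathcal H^n$. So $(\Sigma,G)$ is small and m-stable. By Fact \ref{Wagner} it has an open abelian subgroup $\Sigma_0$.

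We next produce elements of $\Sigma$. For $h\in\mathcal H$ let $\gamma_h=h\circ h_1^{-1}$, a map with domain $h_1(V)$. If $h$ corresponds to $f'\in F_2$, then the graph of $\gamma_h$ is an orbit of $G_{f_1f'}$ on pairs from $Q$. By Lemma \ref{Base}, $\gamma_h\in Q$. Hence $f_1\ind\gamma_h$, and there is an open normal subgroup $U$ of $G$ with $Uf_1\subseteq G_{\gamma_h}f_1$. The same $U$ works for all $h$, since $G_{f_1}$ is transitive on $F_2$.

Let $g\in U$ and $h\in\mathcal H$, and choose $g'\in G_{\gamma_h}$ with $g'f_1=gf_1$. As $g'$ preserves the domain of $\gamma_h$, the map $g\cdot h_1=g'\cdot h_1$ has image $h_1(V)$. So
\[\sigma_g:=h_1^{-1}\circ(g\cdot h_1)\]
is a homeomorphism of $V$, and
\[h\circ\sigma_g=\gamma_h\circ(g'\cdot h_1)=g'\cdot(\gamma_h\circ h_1)=g'\cdot h\in\mathcal H.\]
Thus $\sigma_g\in\Sigma$. It depends continuously on $g$, so after shrinking $U$ we have $\sigma_g\in\Sigma_0$ for all $g\in U$.

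\textit{Step 3: open orbits on pairs.} Let $v_1,v_2\in V$ be independent, and put $w_j=h_1(v_j)\in Q$. Then $v_1v_2\ind w_1w_2$, so the orbit of $(v_1,v_2)$ under $U\cap G_{w_1w_2}$ is open in $V^2$. For $g$ in this subgroup we have $(g\cdot h_1)(gv_j)=w_j$, that is, $\sigma_g(gv_j)=v_j$. So the $\Sigma_0$-orbit of $(v_1,v_2)$ contains a neighborhood of $(v_1,v_2)$.

In particular the $\Sigma_0$-orbit of $v_1$ contains a neighborhood of $v_1$, and we may choose $v_2$ inside it, independent from $v_1$. The stabilizer of $v_1$ in $\Sigma_0$ then fixes $v_2$, because $\Sigma_0$ is abelian. But it also moves $v_2$ over a neighborhood of $v_2$. So $v_2$ is isolated in the infinite compact orbit $V$, which is absurd.
\end{proof}

\section{$\M$-rank in m-stable structures}

Suppose that Theorem \ref{Finite} fails. After naming parameters there is an orbit of rank $\omega$, and by Corollary \ref{Restrict} we may take it to be $X$. Then every imaginary has rank less than $\omega^2$. Define $\dim(a/A)$ by
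\[\M(a/A)=\omega\cdot\dim(a/A)+m,\qquad m<\omega.\]
Fact \ref{Basic}(4) gives $\dim(ab/A)=\dim(a/Ab)+\dim(b/A)$.

Let $p$ be any orbit of rank $\omega$. A \textit{flat} in $p$ is a set
\[\cl(A)=\{a\in p:\dim(a/A)=0\}.\]
This is the complement of the union of the open $G_A$-orbits in $p$. So it is closed and nowhere dense, and we regard it as an imaginary in $\dcl(A)$. The points of a flat $F$ have finite rank over $F$, since their orbits over $F$ are nowhere dense. If $\bar a$ is a maximal independent tuple in $F$, then $F=\cl(\bar a)$ and $\dim F$ is the length of $\bar a$. A \textit{line} is a flat of dimension $2$.

Call $p$ \textit{reduced} if any two distinct points of $p$ are independent. In that case two distinct points lie on exactly one line. For any $p$, the orbit $\{\cl(a):a\in p\}$ has rank $\omega$ and is reduced.

\begin{lemma}\label{Lines}
After naming parameters, there is a reduced orbit of rank $\omega$ with a line $L$ and a point $y\in L\setminus\acl(L)$.
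\end{lemma}
\begin{proof}
Any reduced $p$ has a flat $F$ with a point $y\in F\setminus\acl(F)$: take $F=\cl(B)$, where $\M(y/B)=1$. Choose the named parameters, $p$, $F$ and $y$ so that $n=\dim F$ is minimal. Then $n\geq2$. Suppose $n>2$.

Take $a\in o(y/F)$ with $a\ind_Fy$, and put $y^*=\cl(ay)$. By minimality $y\in\acl(y^*)$, so $y^*\notin\acl(Fa)$. Now name $a$. The orbit of $y^*$ has rank $\omega$, and it is reduced because two distinct lines through $a$ together have dimension $2$ over $a$. The flat which $F$ determines in this orbit has dimension at most $n-1$ and contains $y^*$ as a nonalgebraic point. This contradicts minimality.
\end{proof}

Fix $p$, $L$ and $y$ as in the lemma. By Lemma \ref{Base} there is a tuple $C$, consisting of $L$ and some points of $L$, with $\M(y/C)=1$. Thus $\dim C=2$. We show that the curve $o(y/C)$ has coordinates over a base in general position with respect to $L$.

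\begin{prop}\label{Skew}
The pair $(y,C)$ is linked to some $(u,O)$ with $\dim(C/O)=2$.
\end{prop}
\begin{proof}
First we place $L$ in a suitable plane. Take $x\in o(y/C)$ with $x\ind_Cy$, and $L_1\equiv_xL$ with $L_1\ind_xCy$. Then $L_1\neq L$, and $x$ is the unique common point of these lines. Let $P=\cl(LL_1)=\cl(yL_1)$. Then $\M(y/P)<\omega$. Also $y\ind_CxL_1$, so $y\notin\acl(PC)$. From $x\ind y$ and $L_1\ind_xy$ we get $x\ind_{L_1}y$, so $x\notin\acl(L_1y)$. Since $x\in\dcl(LL_1)$ and $P\in\dcl(L_1y)$, it follows that
\[L\notin\acl(Py).\]

Let $W,B,b$ be given by Lemma \ref{Analysis}. Since $B\ind_{Wy}C$ and $b\in\acl(By)$, we still have $L\notin\acl(Bby)$. Take $C'\equiv_{Bby}C$ with $C'\ind_{Bby}C$. Its line $L'$ passes through $y$ and differs from $L$. So $y\in\dcl(CC')$ and $\dim(CC')=3$.

We have $b\ind_BC$ and $b\ind_BC'$. Hence every $b_1\in o(b/B)$ close enough to $b$ is conjugate to $b$ both over $BC$ and over $BC'$. Choose such a $b_1$ with $b_1\ind_BCC'$, and choose $y_1,y_1'$ with
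\[b_1y_1\equiv_{BC}by,\qquad b_1y_1'\equiv_{BC'}by.\]
Then $E=BCC'$ links $(y_1,C)$ to $(y_1',C')$. As $y_1\notin\acl(Cy)$, we have $y\notin\acl(Cy_1)$.

Now repeat the move, starting from $C'$. There is $g\in G$ with $g(y_1,C)=(y_1',C')$, and we may choose it so that $gE\ind_{C'y_1'}E$. Put $O=gC'$ and $u=gy_1'$. By Lemma \ref{Compose}, $(y_1,C)$ is linked to $(u,O)$.

The point $gy\in\dcl(gE)$ lies on $L'$ and on the line of $O$. It is not algebraic over $C'y_1'$, hence not over $E$, so $gy\neq y$. These two points span $L'$, so $\dim(C'/CO)=0$. By independence $\dim(O/CC')=\dim(O/C'y_1')=1$. Therefore
\[\dim(CO)=\dim(CC'O)=3+1=4,\]
and $\dim(C/O)=2$. Since $y_1\equiv_Cy$, conjugating over $C$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Finite}]
Let $(u,O)$ be as in Proposition \ref{Skew}. Then $\M(y/CO)=1$, and $(y,CO)$ is linked to $(u,O)$. Apply Lemma \ref{Analysis} to $y$, $LO$ and $CO$. We get $LO\subseteq W\subseteq B$ and $b\in\acl(By)$ such that $W\in\acl(LOy)$, $B\ind_Wy$, and $(b,B)$ is linked to $(y,CO)$.

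By Lemma \ref{Compose}, some $E$ links $(b,B)$ to $(u',O)$ with $u'\in o(u/O)$. Conjugating over $Bb$, we may assume $E\ind_{Bb}y$. As $E\ind_Bb$, we get $E\ind_By$. Thus
\[E\ind_Wy,\qquad u'\in\acl(Ey)\setminus\acl(E).\]

Let $y_1,y_2\in o(y/W)$ be independent over $W$, and let $\bar u$ be a finite tuple from $o(u/O)$. The points $y_1,y_2$ are distinct, so they span $L$. Since $\dim(L/O)=2$ and $\bar u$ has finite rank over $O$, we have $\dim(y_1y_2/O\bar u)=2$. So $\M(y_1y_2/O\bar u)=\omega\cdot2$, the largest possible value, and $y_1y_2\ind_O\bar u$. Moreover $W\in\acl(LOy_1)\subseteq\acl(Oy_1y_2)$. Hence $y_1y_2\ind_W\bar u$.

After naming $W$, this contradicts Proposition \ref{TwoPoints} with $Y=o(u/O)$.
\end{proof}

\section{Towers of Curves}\label{Towers}

Without m-stability, Lemma \ref{Base} can fail: a closed set need not be determined by finitely many of its points. We exploit this to prove Theorem \ref{AllOrdinals}.

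Fix a small profinite structure $(W,H)$, with rank $\M_W$, and a nonempty closed invariant set $Y\subseteq W$. We will build a new orbit $X$ covered by copies of $Y$, any two of which have finite intersection. Write $Y$ as the limit of finite $H$-sets $Y_k$ along surjective maps, with $Y_0$ a point. For $y\in Y_{k+1}$, let $\bar y$ be its image in $Y_k$.

\begin{definition}
We define finite sets $X_k$ and sets $\FF_k$ of maps $Y_k\to X_k$. Let $X_0$ be a point, and let $\FF_0$ consist of the only map. Given these at level $k$, let $V_k$ be the $\mathbb F_2$-vector space with basis $\{e_{f,y}:f\in\FF_k,\ y\in Y_{k+1}\}$. Put $X_{k+1}=X_k\times V_k$, and let $\FF_{k+1}$ consist of the maps
\[(f,s)\colon y\mapsto\bigl(f(\bar y),\,s(\bar y)+e_{f,y}\bigr),\qquad f\in\FF_k,\quad s\colon Y_k\to V_k.\]
Let $X$ and $\FF$ be the inverse limits. We call the elements of $\FF$ \textit{curves}.
\end{definition}

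By induction all these maps are injective, so curves are continuous injections $Y\to X$. Over a point of $X_k$, a curve meets at most $|Y_{k+1}|<|V_k|$ points of $X_{k+1}$. So its image is nowhere dense.

Let $G$ be the profinite group of pairs $(g,h)$, where $h\in H$ and $g=(g_k)_k$ is a compatible sequence of permutations of the $X_k$ with $g_k\FF_kh^{-1}=\FF_k$. It acts on $W\sqcup X\sqcup\FF$.

If $h$ and $g_0,\dots,g_k$ satisfy these conditions, they permute the basis of $V_k$, and this gives a canonical choice of $g_{k+1}$. So every $h\in H$ has a canonical lift $\tilde h\in G$, depending continuously on $h$. Also, for any function $t\colon X_k\to V_k$, the \textit{translation} $(x,v)\mapsto(x,v+t(x))$ of $X_{k+1}$ sends $(f,s)$ to $(f,s+t\circ f)$. It therefore extends to an element of $G$ with $h=1$. In particular, the elements with $h=1$ act transitively on $X$.

Let $A$ be a finite tuple of distinct elements of $W\sqcup X\sqcup\FF$. A \textit{coincidence} of $A$ is a true equation $f(y)=f'(y')$ or $f(y)=x$, where $f\neq f'$ and $x$ belong to $A$ and $y,y'\in Y$. We define coincidences at level $k$ in the same way, using the images in $X_k$, $\FF_k$ and $Y_k$.

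\begin{lemma}\label{Coincide}
The tuple $A$ has finitely many coincidences. For all large $k$, each coincidence at level $k$ is the image of one of them.
\end{lemma}
\begin{proof}
Take $k$ so large that distinct curves of $A$ have distinct images in $\FF_k$. For $f\neq f'$ in $\FF_k$, the equation $(f,s)(y)=(f',s')(y')$ implies
\[e_{f,y}+e_{f',y'}=s(\bar y)+s'(\bar y'),\]
which determines $y,y'$ from $\bar y,\bar y'$. So each coincidence at level $k$ has at most one lift to level $k+1$. For coincidences $f(y)=x$ the same follows from injectivity. The number of coincidences at level $k$ is thus eventually constant, and from then on each one lifts uniquely to every level.
\end{proof}

Call $A$ \textit{closed} if it contains all the elements of $Y$ that occur in its coincidences. Any tuple becomes closed on adding these finitely many elements, which are algebraic over it. Let $A^W$ denote the part of $A$ lying in $W$.

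\begin{lemma}\label{Homog}
For every closed $A$ there is $k_0$ with the following property. Suppose $A'$ has the same entries in $W$ as $A$, its other entries agree with those of $A$ at level $k_0$, and it satisfies the coincidences of $A$. Then some $(g,1)\in G$ sends $A'$ to $A$.
\end{lemma}
\begin{proof}
Take $k_0$ large enough for Lemma \ref{Coincide}, and such that the entries of $A$ in $X$ and $\FF$ have distinct images at level $k_0$. Elements with $h=1$ preserve coincidences. So by compactness it suffices to show that if $A'$ agrees with $A$ at some level $k\geq k_0$, then a translation makes them agree at level $k+1$.

At level $k+1$, write the curves of $A$ as $(f_i,s_i)$ and its points as $(x_j,v_j)$. Those of $A'$ are $(f_i,s_i')$ and $(x_j,v_j')$. We need $t\colon X_k\to V_k$ such that
\[t(f_i(z))=s_i(z)+s_i'(z)\quad(z\in Y_k),\qquad t(x_j)=v_j+v_j'.\]
Two of these requirements concern the same point of $X_k$ only at a coincidence at level $k$. That coincidence comes from a coincidence of $A$, which also holds in $A'$. If it is between two curves, then for some $y,y'\in Y_{k+1}$ above it we have
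\[s_i(\bar y)+e_{f_i,y}=s_l(\bar y')+e_{f_l,y'},\qquad s_i'(\bar y)+e_{f_i,y}=s_l'(\bar y')+e_{f_l,y'}.\]
Adding these equations shows that the two requirements agree. The case of a curve and a point is the same, with $v_j$ and $v_j'$ on the right. So $t$ exists.
\end{proof}

\begin{prop}\label{Step}
The structure $(W\sqcup X\sqcup\FF,G)$ is small. If all points of $Y$ have ordinal rank in $W$, then for $x\in X$,
\[\M(x)=\sup_{y\in Y}\bigl(\M_W(y)+1\bigr).\]
\end{prop}
\begin{proof}
By Lemma \ref{Homog}, the orbit of a closed tuple $A$ is determined by three things: the list of its coincidences as equations between entries, the number $k_0$, and the orbit of $A^W$ together with the images at level $k_0$ of the other entries. There are countably many possibilities for each, since $(W,H)$ is small and $G\to H$ is onto. So the structure is small.

Let $A$ be closed. If $h\in H$ fixes $A^W$ and is close to $1$, then Lemma \ref{Homog} applies to $A'=\tilde hA$. So the image of $G_A$ in $H$ is an open subgroup of $H_{A^W}$. For $w\in W$ and closed $A\subseteq B$, it follows that $w\ind_AB$ iff $w\ind_{A^W}B^W$ in $(W,H)$. By induction on rank,
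\[\M(w/A)=\M_W(w/A^W).\]

Now let $x\in X$ and let $A$ be closed. If $x$ is not in $A$ and lies on no curve of $A$, then $Ax$ is closed and has no new coincidences. By Lemma \ref{Homog}, all points near $x$ are conjugate to it over $A$, so $x\ind A$. If $x\in A$, then $\M(x/A)=0$. If $x=f(y)$ with $f\in A$, then $x\nind A$ because curves are nowhere dense. In this case $x$ and $y$ are interdefinable over $A$, so
\[\M(x/A)=\M_W(y/A^W)\leq\M_W(y),\]
with equality when $A=\{f\}$. For each $y\in Y$ some curve sends $y$ to $x$, by transitivity. The formula follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AllOrdinals}]
We induct on $\alpha$, a single point serving for $\alpha=0$. For each $\beta<\alpha$ take a small $(W_\beta,H_\beta)$ with an orbit $Y_\beta$ of rank $\beta$. Let $W$ be the one-point compactification of the disjoint union of the $W_\beta$, acted on by $H=\prod_\beta H_\beta$. This structure is small, and each $Y_\beta$ keeps its rank. Let $Y$ be the union of the $Y_\beta$ and the added point. Proposition \ref{Step} gives a small structure in which the clopen orbit $X$ has rank $\alpha$. Remark \ref{Theories} gives the theory.
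\end{proof}

\begin{remark}
The proof of Proposition \ref{Step} shows that $(X,G)$ by itself has rank $1$. Also, ordinal ranks in a small structure are always countable, since there are only countably many orbits of tuples. So Theorem \ref{AllOrdinals} accounts for all possible ordinal values.

A structure is \textit{m-normal} if for all $a$ and $A$, some clopen neighborhood of $a$ in $o(a/A)$ has finitely many translates under $G_a$. Suppose $x=f(y)$ with $o(y)$ infinite. Every neighborhood of $x$ in $o(x/f)$ is an infinite subset of the curve $f$, and distinct curves have finite intersection. The infinitely many curves $f'$ near $f$ with $f'(y)=x$ are conjugate over $x$, by Lemma \ref{Homog}. So our structures are not m-normal when $\alpha\geq2$. We do not know whether every m-stable small structure is m-normal.
\end{remark}

\section{A Small Heisenberg Group}\label{Heis}

For Theorem \ref{Groups} we build a tower of bilinear maps $\beta_k\colon U_k\times V_k\to W_k$ between finite vector spaces over a finite field $\mathbb F$. Start with $U_0=V_0=\mathbb F$ and $W_0=0$, and put
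\[U_{k+1}=U_k\oplus V_k^*,\qquad V_{k+1}=V_k\oplus U_k^*,\qquad W_{k+1}=W_k\oplus\mathbb F,\]
\[\beta_{k+1}\bigl((u,\phi),(v,\psi)\bigr)=\bigl(\beta_k(u,v),\ \phi(v)+\psi(u)\bigr).\]
Let $\beta\colon U\times V\to W$ be the inverse limit. Let $G$ be the profinite group of linear automorphisms of $(U,V,W,\beta)$ which induce automorphisms at every level. The construction is natural, so any compatible sequence of automorphisms of levels $0,\dots,k$ extends to an element of $G$.

Suppose that $\lambda\in W_k^*$ and that $B_1,B_2$ are bilinear forms on $U_k\times V_k$ with $B_1+B_2=\lambda\circ\beta_k$. Then the maps
\begin{gather*}
(u,\phi)\mapsto(u,\phi+B_1(u,\cdot)),\qquad (v,\psi)\mapsto(v,\psi+B_2(\cdot,v)),\\
(w,t)\mapsto(w,t+\lambda(w))
\end{gather*}
form an automorphism of level $k+1$ which is the identity at level $k$. Call it a \textit{shear}.

\begin{lemma}\label{Shear}
Let $\iota,\iota'$ be embeddings of a finite bilinear structure $(U',V',W')$ into $(U,V,W)$. If they induce the same embedding into some level $k_0$, then they are conjugate under $G$.
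\end{lemma}
\begin{proof}
Suppose they agree at level $k\geq k_0$, and identify $(U',V',W')$ with its image there. At level $k+1$ they differ by linear maps $a\colon U'\to V_k^*$, $b\colon V'\to U_k^*$ and $c\colon W'\to\mathbb F$. Both preserve the bilinear map, so
\[a(u)(v)+b(v)(u)=c(\beta_k(u,v))\qquad(u\in U',\ v\in V').\]
Extend $c$ to $\lambda\in W_k^*$. Define $B_1(u,v)$ to be $a(u)(v)$ on $U'\times V_k$, and to be $\lambda(\beta_k(u,v))-b(v)(u)$ on $U_k\times V'$. The two definitions agree on $U'\times V'$, so they extend to a bilinear form on $U_k\times V_k$. Put $B_2=\lambda\circ\beta_k-B_1$. The resulting shear makes the embeddings agree at level $k+1$. The lemma follows by induction and compactness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Groups}]
Let $R=U\times V\times W$. The coordinates of a finite tuple from $R$ generate a finite bilinear structure, which embeds into some level $k_0$. By Lemma \ref{Shear}, the orbit of the tuple is determined by $k_0$ and its image at that level. So $(R,G)$ is small.

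Given $k$, choose $u\in U$ whose image in $U_k$ is zero and whose image $u'$ in $U_{k+1}$ is not. Choose $\psi\in U_{k+1}^*$ with $\psi(u')\neq0$, and $v\in V$ with image $(0,\psi)$ in $V_{k+2}$. Then $\beta(u,v)\neq0$. So $\beta$ does not vanish on any pair of open subspaces.

Make $R$ a ring by
\[(u,v,w)(u',v',w')=(0,0,\beta(u,v')),\]
and a group by $r\circ r'=r+r'+rr'$. Both structures are profinite and $G$-invariant. The ring product of $(u,0,0)$ and $(0,v,0)$ is $(0,0,\beta(u,v))$, and so is their group commutator. Hence no open subring is null and no open subgroup is abelian.
\end{proof}

\section{References}

\noindent[CHL] Cherlin, Gregory, Leo Harrington, and Alistair Lachlan. $\aleph_0$-categorical, $\aleph_0$-stable structures. \textit{Annals of Pure and Applied Logic}, vol. 28, 1985, pp. 103--35.

\medskip\noindent[FJM] Freitag, James, R\'emi Jaoui, and Rahim Moosa. When any three solutions are independent. \textit{Inventiones Mathematicae}, vol. 230, 2022, pp. 1249--65.

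\medskip\noindent[HO] Hodkinson, Ian, and Martin Otto. Finite conformal hypergraph covers and Gaifman cliques in finite structures. \textit{The Bulletin of Symbolic Logic}, vol. 9, 2003, pp. 387--405.

\medskip\noindent[KW] Krupi\'nski, Krzysztof, and Frank Wagner. Small profinite groups and rings. \textit{Journal of Algebra}, vol. 306, 2006, pp. 494--506.

\medskip\noindent[L] Lange, Michael. Lascar Rank in Expansions. arXiv preprint 2609.14698 (2026).

\medskip\noindent[N1] Newelski, Ludomir. $\M$-rank and meager types. \textit{Fundamenta Mathematicae}, vol. 146, 1995, pp. 121--39.

\medskip\noindent[N2] Newelski, Ludomir. $\M$-gap conjecture and m-normal theories. \textit{Israel Journal of Mathematics}, vol. 106, 1998, pp. 285--311.

\medskip\noindent[N3] Newelski, Ludomir. Small profinite groups. \textit{The Journal of Symbolic Logic}, vol. 66, 2001, pp. 859--72.

\medskip\noindent[N4] Newelski, Ludomir. Small profinite structures. \textit{Transactions of the American Mathematical Society}, vol. 354, 2002, pp. 925--43.

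\medskip\noindent[P] Pillay, Anand. \textit{Geometric Stability Theory}. Oxford Logic Guides, vol. 32. Oxford University Press, 1996.

\medskip\noindent[W] Wagner, Frank. Small profinite m-stable groups. \textit{Fundamenta Mathematicae}, vol. 176, 2003, pp. 181--91.

\end{document}
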